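\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\Pf}{P_{\mathrm f}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\title{Spectral theory for $1$-body Stark operators in non-relativistic QED}
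\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider a spinless one-electron atom or molecule in a constant electric field, coupled to the quantized radiation field. For every non-zero field strength and every non-zero coupling constant, and without infrared cut-off, we prove that there are no eigenvalues and that the spectrum is purely absolutely continuous. At all energies we obtain the limiting absorption principle, radiation condition bounds, analytic continuation of the resolvent and Sommerfeld's uniqueness. Complete ionization and short-range asymptotic completeness follow. Point Coulomb nuclei are allowed. The proof replaces Carleman estimates by an argument with photons: crossing symmetry implies that no soft pulse of light moving along the field could ionize a bound state, whereas we construct such a pulse that would.
\end{abstract}
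\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Stark effect for an electron that can emit and absorb light. Write $x=(x_1,x_\perp)\in\R\times\R^2$ for its position, and let a constant force $F>0$ act in the $x_1$-direction. In units with $\hbar=c=m=1$, the Pauli--Fierz Hamiltonian of non-relativistic QED is
\begin{equation}\label{H}
H=\tfrac12\bigl(p-A(x)\bigr)^2+\Hf-Fx_1+V;\quad p=-\ii\nabla .
\end{equation}
Here $A$ is the quantized vector potential with an ultraviolet cut-off, $\Hf$ is the photon energy, and $V$ is, for instance, the Coulomb potential of finitely many nuclei.

We show that $H$ has no bound states and has purely absolutely continuous spectrum, however weak the force and however strong the coupling. We also prove LAP (the limiting absorption principle), radiation condition bounds and Sommerfeld's uniqueness, with no exceptional energies. Section~\ref{s2} contains the precise statements.

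Without photons this theory goes back to \cite{AH,He,Ya}, with $N$-body versions in \cite{Si2,HMS}. Our starting point is the work of Adachi, Itakura, Ito and Skibsted \cite{AIIS}, who proved these results for $A=0$ in sharp form. With photons, the literature known to us concerns $F=0$. There, absence of excited eigenvalues and LAP have been proved for small coupling and below the ionization threshold, see \cite{BFS,FGSi} and the review \cite[Section~2.9]{Gr2}. For confined, infrared regular models \cite{GGM} gives LAP at any coupling, but only away from eigenvalues, which are not excluded. We know of no earlier result on the spectral type of \eqref{H} with $F\ne0$ and non-zero coupling, beyond the elementary case $\sup\partial_1V<F$.

The methods used for $A=0$ meet three obstacles. There is no local compactness, since photons can escape while the electron stays behind. The coupling is not a perturbation that decays at infinity, and the falling electron gains unlimited energy with which to radiate. Finally, Carleman estimates for Stark operators use the sign of the force, which is destroyed by the unbounded quantized Lorentz force.

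Our proof exploits the photons instead. A bound state cannot emit radiation. The electron is essentially confined to a half-space, so a complex Lorentz boost along the $x_1$-axis continues emission amplitudes into absorption amplitudes. We deduce that a bound state cannot be ionized by soft photons moving along the force, and hence not by any coherent pulse of them. We then construct a pulse of this kind that does ionize it.

Several ingredients are borrowed. Complex boosts as a source of crossing are familiar from Bisognano--Wichmann \cite{BW}, and the conflict between causality and positivity of energy from Reeh--Schlieder \cite{ReS} and Hegerfeldt \cite{Hg}. For asymptotic fields, and the fact that they annihilate bound states, see \cite{DG,FGSc}. We also use translation analyticity \cite{AH}, deformation by a vector field \cite{Si1,Hu}, the hyperbolic tangent commutator of Howland and Kato \cite{Ka,HK}, and the classical conservation of energy minus longitudinal momentum in a plane wave. Ionization by strong classical pulses in the dipole approximation is studied in \cite{FPS}.

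Section~\ref{s3} collects domain properties and a commutator computation. Section~\ref{s4}, the main part, proves the absence of bound states. Section~\ref{s5} derives the resolvent bounds and their applications.

\section{Setting and results}\label{s2}

Let $\mathcal F$ be the symmetric Fock space over $L^2(\R^3;\mathbb C^2)$, and let $\cH=L^2(\R^3)\otimes\mathcal F$. With the polarization vectors $\varepsilon(k)=(0,k_3,-k_2)/|k_\perp|$ and $\varepsilon'(k)=k\times\varepsilon(k)/|k|$, set
\[
A_j(x)=a(G_{j,x})+a^*(G_{j,x});\quad
G_{j,x}(k)=\frac{\kappa(|k|)}{\sqrt{2|k|}}\,\e^{-\ii k\cdot x}\bigl(\varepsilon_j(k),\varepsilon'_j(k)\bigr).
\]
The charge is included in the form factor $\kappa$. We write
\[
\Pi=p-A(x),\quad \Hf=\dd\Gamma(|k|),\quad \Pf=\dd\Gamma(k_1),\quad P=p_1+\Pf .
\]
Further, $\la t\ra=(1+|t|^2)^{1/2}$, $r=\la x\ra$, $\la X\ra_u=\la u,Xu\ra$, and $1(\cdot)$ denotes a spectral projection. Inner products are linear in the second entry.

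\begin{cond}\label{c1}
The function $\kappa$ is real and measurable. For some $c,C>0$ and $\Lambda\in(0,1]$ it satisfies $|\kappa(\omega)|\le C\e^{-c\omega}$ for all $\omega\ge0$, and $|\kappa(\omega)|\ge c$ for $\omega\le\Lambda$.
\end{cond}

\begin{cond}\label{c2}
There are $J\ge0$ points $y_j\in\R^3$ and real functions $V_0,Z_j$ with
\[
V(x)=V_0(x)+\sum_{j=1}^J\frac{Z_j(|x-y_j|)}{|x-y_j|},
\]
such that for some $c,C>0$ and $\mu\in(0,1]$:
\begin{enumerate}
\item each $Z_j$ extends to a bounded holomorphic function on $\{|\arg\zeta|<c\}$;
\item $V_0$ is $C^1$ with bounded gradient, and it extends holomorphically in $x_1$ to $\{|\Im x_1|<c\}$, where $|V_0|+r|\partial_1V_0|\le Cr^{-\mu}$.
\end{enumerate}
\end{cond}

\begin{remark*}
Sharp and Gaussian cut-offs with any non-zero charge are covered, as are Coulomb and Yukawa potentials. Unlike \cite{AIIS} we need analyticity of the potential. Spin and systems of several electrons are not treated.
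\end{remark*}

Both conditions are assumed from now on. By Lemma~\ref{sa}, the operator \eqref{H} is essentially self-adjoint on the elements of $\cD(p^2+\Hf)$ with compact support in $x$. We denote the closure by $H$. Our main theorem excludes even approximate eigenvectors that stay near the nuclei.

\begin{thm}\label{main}
For every compact interval $I$ and every $\epsilon>0$ there is $C>0$ such that
\[
\|r^{-1}u\|\le\epsilon\|u\|+C\|(H-\lambda)u\|\quad\text{for all }\lambda\in I,\ u\in\cD(H).
\]
\end{thm}

It is proved in Section~\ref{s4}. Letting $\epsilon\to0$ for an eigenvector gives the following.

\begin{corollary}\label{pp}
The operator $H$ has no eigenvalues.
\end{corollary}

We turn to the resolvent $R(z)=(H-z)^{-1}$. Our \emph{conjugate operator} is the total momentum $P$, modified near the nuclei:
\[
Q=\tfrac12(gp_1+p_1g)+\Pf;\quad g(x)=\prod_{j=1}^J\bigl(1-\e^{-(x-y_j)^2}\bigr).
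\]
Let $1_n=1(n\le Q<n+1)$ for $n\in\mathbb Z$. Following Mourre \cite{Mo}, we use the space $\cB\subset\cH$ and its dual $\cB^*$ with the norms
\[
\|\psi\|_{\cB}=\sum_n\|1_n\psi\|,\quad \|\phi\|_{\cB^*}=\sup_n\|1_n\phi\|.
\]
Bounds from $\cB$ to $\cB^*$ imply those between the dyadic Besov spaces of $Q$. Put $I_\pm=\{z\mid \Re z\in I,\ 0<\pm\Im z\le1\}$.

\begin{thm}\label{lap}
For every compact interval $I$ there is $C>0$ such that $\|R(z)\psi\|_{\cB^*}\le C\|\psi\|_{\cB}$ for all $z\in I_\pm$ and $\psi\in\cB$.
\end{thm}

Outgoing waves move towards $Q=+\infty$. The radiation condition bounds express this with exponential weights.

\begin{thm}\label{rad}
For every compact interval $I$ there are $b,C>0$ such that
\[
\|\e^{\mp bQ}R(z)\psi\|\le C\|\e^{\mp bQ}\psi\|\quad\text{for }z\in I_\pm,\ \psi\in\cD(\e^{\mp bQ}).
\]
Moreover, $\e^{\mp bQ}R(z)\e^{\pm bQ}$ extends to a holomorphic family of bounded operators on a neighbourhood of $\overline{I_\pm}$.
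\end{thm}

Thus $H$ has no thresholds, although the photons are massless. We give three applications.

\begin{corollary}\label{ac}
The spectrum of $H$ is purely absolutely continuous and equals $\R$.
\end{corollary}

For $\phi\in\cB^*$ and $\psi\in\cB$, the equation $(H-\lambda)\phi=\psi$ will mean that $\la(H-\lambda)w,\phi\ra=\la w,\psi\ra$ for all $w\in\cD(H)$ with $w,Hw\in\cB$.

\begin{corollary}\label{som}
Let $\lambda\in\R$ and $\psi\in\cB$. The weak-star limits $R(\lambda\pm\ii0)\psi$ exist in $\cB^*$. An element $\phi\in\cB^*$ equals $R(\lambda\pm\ii0)\psi$ if and only if
\[
(H-\lambda)\phi=\psi\quad\text{and}\quad\lim_{n\to\mp\infty}\|1_n\phi\|=0 .
\]
\end{corollary}

This is LAP with Sommerfeld's uniqueness, and the case $\psi=0$ is Rellich's theorem.

\begin{corollary}\label{ion}
Every state ionizes: $\|1(|x|\le R)\e^{-\ii tH}u\|\to0$ as $t\to\pm\infty$, for all $u\in\cH$ and $R>0$. Let $H'$ be defined with a second potential $V'$ satisfying Condition~\ref{c2}. If $V-V'=O(|x|^{-1-\epsilon})$ at infinity for some $\epsilon>0$, then the strong limits of $\e^{\ii tH}\e^{-\ii tH'}$ as $t\to\pm\infty$ exist and are unitary.
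\end{corollary}

Theorems~\ref{lap} and \ref{rad} and Corollaries~\ref{ac}--\ref{ion} are proved in Section~\ref{s5}.

\section{Conjugate operator}\label{s3}

Fix a smooth non-increasing function $\chi$ with $\chi(s)=1$ for $s\le1$ and $\chi(s)=0$ for $s\ge2$. Put $\chi_R=\chi(r/R)$ and $\varrho=1+\sum_j|x-y_j|^{-1}$. The letter $h$ denotes functions in $C_{\rm c}^\infty(\R)$, and $a^\#$ stands for $a$ or $a^*$.

\subsection{Domains and weights}

We shall also need the energy in a frame moving with the speed of light. Let $T=\Hf-\Pf=\dd\Gamma(|k|-k_1)\ge0$. For an a.e.\ positive function $m(k)$ one has the standard bound
\[
\|a^\#(f)u\|\le(\|f\|+\|m^{-1/2}f\|)\,\|(\dd\Gamma(m)+1)^{1/2}u\|.
\]
Since $\varepsilon_1^2+\varepsilon_1'^2=|k_\perp|^2/|k|^2$ and $|k_\perp|^2\le2|k|(|k|-k_1)$, it gives
\begin{equation}\label{Tb}
\|A_1(x)u\|+|s|^{-1}\|(A(x+se_2)-A(x))u\|\le C\|(T+1)^{1/2}u\|,
\end{equation}
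where $e_j$ are the coordinate vectors. For $\nu=0,1$ let $K_\nu$ be the Friedrichs extension of $\frac12\Pi^2+\Hf-\nu P$ from $\cD(p^2+\Hf)$. Here $K_1=\frac12\Pi^2-\Pi_1+T-A_1$. By \eqref{Tb}, and by the diamagnetic and Hardy inequalities,
\begin{equation}\label{hardy}
K_\nu\ge\tfrac14\Pi^2+\tfrac12T-C,\qquad \|\varrho u\|\le C(\|\Pi u\|+\|u\|).
\end{equation}
We use the theorem of Hiroshima \cite{Hi} and Hasler--Herbst \cite{HH}: if $|k|^{-1}\kappa(|k|)$ and $|k|^{1/2}\kappa(|k|)$ belong to $L^2(\R^3)$, then $\cD(K_0)=\cD(p^2+\Hf)$, with no smallness assumption.

\begin{lemma}\label{sa}
Let $\nu\in\{0,1\}$, and let $U$ be a real function with $|U|\le C_0\varrho$. Then $K_\nu-Fx_1+U$ is essentially self-adjoint on the compactly supported elements of $\cD(K_\nu)$. Let $L$ be its closure. For $u\in\cD(L)$ and real $\phi\in C_{\rm c}^\infty(\R^3)$ we have $\phi u\in\cD(K_\nu)$ and
\begin{equation}\label{ims}
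\tfrac18\|\Pi\phi u\|^2\le\Re\la\phi u,\phi Lu\ra+\la Fx_1+C\ra_{\phi u}+\tfrac12\||\nabla\phi|u\|^2 .
\end{equation}
For any $\beta,\lambda>0$,
\begin{equation}\label{agmon}
\|\e^{-\beta x_1}1(|L|\le\lambda)\|+\|\e^{-\beta x_1}\Pi\,1(|L|\le\lambda)\|\le C_{\beta,\lambda}.
\end{equation}
The constants depend on $U$ only through $C_0$.
\end{lemma}

\begin{proof}
Multiplication by $\phi$ preserves $\cD(K_\nu)$, and $[K_\nu,\phi]=-\ii\nabla\phi\cdot(\Pi-\nu e_1)-\frac12\Delta\phi$. Let $u\in\cD(L^*)$. For $w\in\cD(K_\nu)$,
\[
\la\phi u,K_\nu w\ra=\la L^*u,\phi w\ra-\la u,(U-Fx_1)\phi w\ra-\la u,[K_\nu,\phi]w\ra .
\]
This is bounded by $C(\|\Pi w\|+\|w\|)$, so $\phi u$ lies in the form domain of $K_\nu$ for every $\phi$. We may then move $U$ and $\Pi$ to the left entry and obtain the bound $C\|w\|$. Thus $\phi u\in\cD(K_\nu)$. The IMS formula and \eqref{hardy} give \eqref{ims} for $L^*$. Taking $\phi=\chi_{2R}$ shows that $\|[K_\nu,\chi_R]u\|\le CR^{-1/2}(\|u\|+\|L^*u\|)$. Hence $\chi_Ru\to u$ in the graph norm, and $L^*=L$.

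The last bound is an Agmon estimate, cf.\ \cite{Gr1}. By approximation, \eqref{ims} holds for $\phi=(\epsilon+\e^{\beta x_1})^{-1}$. Uniformly in $\epsilon>0$,
\[
(Fx_1+C)\phi^2+\tfrac12|\nabla\phi|^2\le C_1-(\lambda+1)\phi^2 .
\]
Let $m=\|\phi\,1(|L|\le\lambda)\|$. Unit vectors $u\in\Ran1(|L|\le\lambda)$ then satisfy
\[
\tfrac18\|\Pi\phi u\|^2+(\lambda+1)\|\phi u\|^2\le\lambda m^2+C_1 .
\]
So $m^2\le C_1$, and \eqref{agmon} follows as $\epsilon\to0$.
\end{proof}

For $L=H$, use \eqref{ims} with $\phi=r^N\chi_R$ and let $R\to\infty$. Together with $\cD(K_0)=\cD(p^2+\Hf)$ this yields
\begin{gather}
\|r^N\Pi u\|\le C\bigl(\|r^{N+1/2}u\|+\|r^{N-1/2}Hu\|\bigr),\quad N\ge-\tfrac12,\label{wPi}\\
\|\varrho u\|+\|(p^2+\Hf)r^{-1}u\|\le C\|(H+\ii)u\|.\label{ell}
\end{gather}
In particular $\|[H,r^N]u\|\le C(\|r^{N-1/2}u\|+\|r^{N-3/2}Hu\|)$ for $N\ge\frac12$. This holds uniformly when $r$ is replaced by $r/(1+\epsilon r)$ in the commutator. Induction on $2N\in\mathbb N$ and Duhamel's formula now show that $r^N(H+\ii)^{-1}r^{-N}$ is bounded, and that $r^N\e^{-\ii tH}(H+\ii)^{-2N}r^{-N}=O(\la t\ra^{2N})$. By Fourier inversion,
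\begin{equation}\label{prop}
\|r^N\e^{-\ii tH}h(H)r^{-N}\|\le C\la t\ra^{2N}.
\end{equation}
The cases $N=\frac12,1$ of the commutator bound also show that $\e^{-\ii tH}$ is a strongly continuous group on
\[
\cD_1:=\cD(H)\cap\cD(r)=\cD(p^2+\Hf)\cap\cD(r).
\]
Commutators with field operators are computed below on smooth vectors with finitely many photons, and extend as forms to $\cD_1$.

\subsection{Commutator computation}

\begin{lemma}\label{ana}
For small real $s$ the unitary $\e^{\ii sQ}$ preserves $\cD(H)$, and
\[
H(s):=\e^{\ii sQ}H\e^{-\ii sQ}=H-Fs+B(s).
\]
The map $s\mapsto B(s)\in\mathcal L(\cD(H),\cH)$ extends holomorphically to a disc about $0$, on which $\|rB(s)(H+\ii)^{-1}\|\le C|s|$.
\end{lemma}

\begin{proof}
The group $\e^{\ii sQ}$ translates the photons, and moves the electron by the flow $\Phi_s(x)=x+(s+d_s(x))e_1$ of $g\partial_1$. The function $1-g$ is entire and has Gaussian decay on $\{|\Im x_1|\le1\}$. Hence $d_s$ is holomorphic for small $s$, and $d_s$ and its $x$-derivatives are $O(|s|\e^{-|x|})$.

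Conjugation leaves $\Hf$ unchanged. It replaces $x_1$ by $x_1+s+d_s$, $A(x)$ by $A(x+d_se_1)$, and $V$ by $V\circ\Phi_s$. It adds to $p$ a first order differential operator whose coefficients obey the bounds for $d_s$. Since $\kappa$ decays exponentially, $A(x+d_se_1)-A(x)$ continues holomorphically as the sum of a creation and an annihilation operator. Their kernels, and the $x$-derivatives of these, are $O(|s|\e^{-|x|})$ in the norm $\|f\|+\||k|^{-1/2}f\|$. By \eqref{ell} these terms obey the asserted bound, and so does $V_0\circ\Phi_s-V_0$.

For the singular terms let $q(s)=(\Phi_s(x)-y_j)^2$. Then $q'=2(\Phi_s(x)-y_j)_1\,g(\Phi_s(x))$, and $g\circ\Phi_s$ contains the factor $1-\e^{-q}$. So $|q'|\le C|q|$, and $q(s)=q(0)(1+O(|s|))$ uniformly in $x$. By Cauchy's estimate, $Z_j(\sqrt q)/\sqrt q$ changes by at most $C|s||x-y_j|^{-1}\le C|s|r^{-1}\varrho$, and \eqref{ell} applies again. The identity extends from the compactly supported core, because $B(s)$ has small relative bound.
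\end{proof}

For $b>0$ and $\ell\in\R$ set
\[
\sigma=\sigma_\ell=1/\cosh\bigl(b(Q-\ell)\bigr),\quad \tau=\tau_\ell=\tanh\bigl(b(Q-\ell)\bigr).
\]

\begin{lemma}\label{comm}
There are $b_0,C>0$ such that for $0<b\le b_0$, $\ell\in\R$ and $u\in\cD(H)$ we have $\sigma u\in\cD(H)$ and
\begin{gather}
\|[H,\sigma]u\|\le Cb\|(H+\ii)\sigma u\|,\qquad \|(H+\ii)\sigma u\|\le2\|\sigma(H+\ii)u\|,\label{ca}\\
\la\ii[H,\tau]\ra_u:=-2\Im\la Hu,\tau u\ra\ge Fb\|\sigma u\|^2-Cb\|r^{-1}\sigma u\|\,\|(H+\ii)\sigma u\|.\label{cb}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{ana}, $\e^{\ii sQ}$ is a strongly continuous group on $\cD(H)$ of norm at most $C\e^{C|s|}$. Since $\sigma=\int\e^{\ii s(Q-\ell)}(2b\cosh(\pi s/2b))^{-1}\dd s$, the operator $\sigma$ is bounded on $\cD(H)$ for small $b$. By density it suffices to treat $u\in\e^{-\epsilon Q^2}\cD(H)$.

Put $v=\sigma u$ and $E=\e^{b(Q-\ell)}$. The function $\e^{-\ii sQ}v$ is entire with values in $\cD(H)$, so analytic continuation gives $HE^{\pm1}v=E^{\pm1}H(\pm\ii b)v$. Inserting $2u=Ev+E^{-1}v$ and $2\tau u=Ev-E^{-1}v$, we obtain
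\[
\sigma Hu=\sum_\pm\tfrac12(1\pm\tau)H(\pm\ii b)v,\qquad -2\Im\la Hu,\tau u\ra=-\Im\la v,H(\ii b)v\ra .
\]
The assertions follow from Lemma~\ref{ana} for small $b_0$.
\end{proof}

\section{Absence of bound states}\label{s4}

We prove Theorem~\ref{main} by contradiction. Without local compactness its failure gives only a sequence of approximate eigenvectors, so we work with sequences throughout.

For a bounded sequence $u=(u_n)$ in $\cH$ let $\|u\|_*=\limsup_n\|u_n\|$. Operators act termwise, and $u(t)=\e^{-\ii tH}u$. Bounds on $\|\cdot\|_*$ pass under integrals by Fatou's lemma, since our integrands always have an integrable majorant independent of $n$. A bounded sequence contained in $\Ran1(|H|\le\lambda)$ for some $\lambda$ is called
\begin{itemize}
\item \emph{regular} if $\sup_n\|r^Nu_n\|<\infty$ for all $N$;
\item \emph{trapped} if $\|1(\pm Q>F|t|/4)u(t)\|_*\to0$ as $t\to\pm\infty$, for both signs.
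\end{itemize}

Next we specify the photons. Fix
\[
\gamma=Fb_0/8,\qquad k_0=\min\{\Lambda/2,\ \pi\gamma/(4\sinh\pi^2)\},
\]
and let
\[
\Omega=\{k\mid k_\perp\ne0,\ k_1>\tfrac23|k|,\ |k|<\Lambda\},\quad
\Omega_0=\{k\mid 0<2|k_\perp|<k_1,\ |k|<k_0\}.
\]
Let $\cT$ be the space of functions $f(k)=\bigl(\sqrt{2|k|}\,c(k)/\kappa(|k|),\,0\bigr)$ with $c\in C_{\rm c}^\infty(\Omega)$, extended by zero outside $\Omega$. Let $\cT_0\subset\cT$ correspond to $c\in C_{\rm c}^\infty(\Omega_0)$. Put $f_t=\e^{-\ii t|k|}f$ and $W(f)=\exp(a^*(f)-a(f))$. We shall see that the isometries
\[
W_-(f)=\operatorname*{s-lim}_{t\to-\infty}\e^{\ii tH}W(f_t)\e^{-\ii tH},\quad f\in\cT,
\]
exist. They add an incoming pulse to a state. The theorem reduces to three propositions.

\begin{proposition}\label{P1}
If Theorem~\ref{main} fails, there are $\lambda_0\in\R$ and a regular trapped sequence $u$ of unit vectors with $\|(H-\lambda_0)u\|_*=0$.
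\end{proposition}

\begin{proposition}\label{P2}
For such a sequence $u$ and every $f\in\cT_0$,
\[
\lim_{R\to\infty}\sup_t\|1(r>R)\e^{-\ii tH}W_-(f)u\|_*=0 .
\]
\end{proposition}

\begin{proposition}\label{P3}
For every regular trapped sequence $u$ of unit vectors there is $f\in\cT_0$ such that $\|1(x_1\le t/2)\e^{-\ii tH}W_-(f)u\|_*\le\frac12$ for all large $t$.
\end{proposition}

As $W_-(f)$ is isometric, the conclusions of Propositions~\ref{P2} and \ref{P3} contradict each other, and Theorem~\ref{main} follows. The propositions are proved in the next three subsections.

\subsection{A priori decay estimates}

\begin{lemma}\label{Qdec}
A trapped sequence $u$ in $\Ran1(|H|\le\lambda)$ satisfies
\[
\sup_t\|1(|Q|\ge\ell)u(t)\|_*\le C_\lambda\e^{-b_0\ell}\|u\|_*\quad\text{for }\ell\ge0 .
\]
The sequences $u(t)$ and $Hu$ are again trapped.
\end{lemma}

\begin{proof}
Take $b=b_0$ and $\lambda\ge1$. For $v\in\cD(H)$ and $m\ge1$, \eqref{ell} gives
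\begin{align*}
\|r^{-1}\sigma v\|^2&\le\|\la Q\ra r^{-2}\sigma v\|\,\|\la Q\ra^{-1}\sigma v\|\\
&\le C\|(H+\ii)\sigma v\|\bigl(m^{-1}\|\sigma v\|+2\e^{b(m-|\ell|)}\|v\|\bigr).
\end{align*}
Thus, by Lemma~\ref{comm}, for any $\delta>0$,
\[
\la\ii[H,\tau_\ell]\ra_v\ge Fb\|\sigma_\ell v\|^2-\delta\bigl(\|\sigma_\ell v\|^2+\|\sigma_\ell Hv\|^2\bigr)-C_\delta\e^{-2b|\ell|}\|v\|^2 .
\]
Let $v\in\Ran1(|H|\le\lambda)$. Apply this to $v^{(j)}(t)$, where $v^{(j)}=(H/2\lambda)^jv$, and sum over $j\ge0$. Choose $\delta(1+4\lambda^2)=Fb/2$. Since $\partial_\ell\tau_\ell=-b\sigma_\ell^2$,
\[
\frac{\dd}{\dd t}\sum_j\la\tau_{\ell+Ft/2}\ra_{v^{(j)}(t)}\ge-C\e^{-2b|\ell+Ft/2|}\|v\|^2 .
\]
For $\ell,t\ge0$ it follows that
\[
\|1(Q\ge\ell)v\|^2\le\sum_j\la1+\tau_{\ell+Ft/2}\ra_{v^{(j)}(t)}+C\e^{-2b\ell}\|v\|^2 .
\]
Now let $v=h(H)u$. Each $v^{(j)}$ is an integral of $u(s)$ against an $L^1$ function of $s$. As $u$ is trapped, $\|1(Q>Ft/3)v^{(j)}(t)\|_*\to0$ when $t\to\infty$. Taking first $\limsup_n$ and then $t\to\infty$ therefore removes the sum. For $Q\le-\ell$ argue with $1-\tau$ and $t\to-\infty$. We obtain the stated bound for every $h(H)u$. These sequences include $u(t)$ and $Hu(t)$, and the bound implies trapping.
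\end{proof}

\begin{lemma}\label{xdec}
A trapped sequence satisfies $\sup_t\|1(R\le r\le2R)u(t)\|_*=O(R^{-\infty})$. If it is also regular, then for every $N$
\begin{equation}\label{loc}
\sup_t\bigl(\|r^Nu(t)\|_*+\|r^N\Pi u(t)\|_*+\|\Hf u(t)\|_*\bigr)<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda$. Let $m(R)$ be the supremum of $\|1(R\le r\le2R)u\|_*$ over trapped sequences in $\Ran1(|H|\le\lambda)$ with $\|u\|_*\le1$. This class is invariant under $\e^{-\ii tH}$ and $H/\lambda$. Put $\tilde m=\sum_{|j|\le2}m(2^jR)$.

For large $R$ take $b=R^{-1/6}$, $\ell=0$, $\phi=\chi_{2R}-\chi_{R/2}$ and $v=\phi u(t)$. By \eqref{ims},
\[
\|[H,\phi]u(t)\|_*\le Cb^3\tilde m,\qquad \|(H+\ii)v\|_*\le C\tilde m .
\]
Since $[r^{-1},\sigma]=O(b)$, we have $\|r^{-1}\sigma v\|\le Cb\|v\|$. All iterated commutators of $\phi$ with $Q$ are bounded uniformly in $R$, so $1(|Q|>2/b)\,\phi\,1(|Q|\le1/b)=O(b^\infty)$. Lemma~\ref{Qdec} then gives $\|1(|Q|>2/b)v\|_*=O(R^{-\infty})$. Hence Lemma~\ref{comm} yields
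\[
\frac{\dd}{\dd t}\la\tau\ra_{v_n}\ge C^{-1}b\|v_n\|^2-\epsilon_n(t),\qquad \Bigl|\frac{\dd}{\dd t}\|v_n\|^2\Bigr|\le\epsilon_n'(t),
\]
where $\limsup_n\epsilon_n\le Cb^2\tilde m^2+O(R^{-\infty})$ and $\limsup_n\epsilon'_n\le Cb^3\tilde m^2$, uniformly in $t$. Integrating over $0\le t\le b^{-2}$ we find
\[
m(R)^2\le CR^{-1/6}\tilde m^2+O(R^{-\infty}).
\]
Iteration from $m\le1$ gives $m(R)=O(R^{-\infty})$. For a regular sequence and fixed $t$, the sum over dyadic shells converges uniformly in $n$ by \eqref{prop}. This bounds $\|r^Nu(t)\|_*$ and $\|r^NHu(t)\|_*$, and \eqref{wPi} and \eqref{ell} give the rest.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
If the theorem fails, there are $\lambda_0$, $\epsilon>0$ and unit vectors $v_n$ with $(H-\lambda_0)v_n\to0$ and $\|r^{-1}v_n\|\ge\epsilon$. Pass to a subsequence for which $m_j=\lim_n\|1(r\le j)v_n\|^2$ exists for all $j\in\mathbb N$. Then $m_j\uparrow m>0$. Let $R_n\to\infty$ so slowly that $\|1(r\le2R_n)v_n\|^2\to m$, and let $h=1$ near $\lambda_0$.

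By \eqref{wPi}, $(H-\lambda_0)\chi_{R_n}v_n\to0$. Hence $v'_n=h(H)\chi_{R_n}v_n$ differs from $\chi_{R_n}v_n$ by $o(1)$. So $\|v_n'\|^2\to m$, and $\|1(r>j)v'\|_*\to0$ as $j\to\infty$. By \eqref{ell}, also $\|1(|Q|>\ell)v'\|_*\to0$ as $\ell\to\infty$. Since $\|v'(t)-\e^{-\ii t\lambda_0}v'\|_*=0$, the sequence $v'$ is trapped.

Now let $R_n'\to\infty$ so slowly that, for large $n$ and $2^j\le2R'_n$,
\[
\|1(2^j\le r\le2^{j+1})v'_n\|\le\|1(2^j\le r\le2^{j+1})v'\|_*+2^{-j^2}.
\]
By Lemma~\ref{xdec} and \eqref{prop}, the sequence $h(H)\chi_{R'_n}v'_n$ is regular. It differs from $v'_n$ by $o(1)$, and normalizing it gives $u$.
\end{proof}

\subsection{Crossing}

For $f\in\cT$ with symbol $c$, the commutator $[A(x),a^*(f_t)]$ is the divergence free wave
\[
w_f(t,x)=\int\varepsilon(k)\,\e^{\ii(k\cdot x-|k|t)}c(k)\,\dd k .
\]
Introduce the rapidity $\theta$ by $k_1=|k_\perp|\sinh\theta$ and $|k|=|k_\perp|\cosh\theta$. Note that $\varepsilon$ does not depend on $\theta$. For $f\in\cT_0$, and $\zeta=\xi+\ii\alpha$ in the rectangle
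\[
\mathcal R=\{|\xi|\le\tfrac12,\ 0\le\alpha\le\pi\},
\]
define the boosted wave
\begin{gather*}
w^\zeta(t,x)=\int\varepsilon\,\e^{\ii k_\perp\cdot x_\perp+\ii\Xi(\theta+\zeta)}|k|c(k)\,\dd\theta\,\dd k_\perp;\\
\Xi(\theta)=|k_\perp|(x_1\sinh\theta-t\cosh\theta).
\end{gather*}
On the support of $c$ we have $\tanh(\theta+\xi)>\frac23$ and $|k_\perp|\cosh(\theta+\xi)<2k_0\le\Lambda$. Since $\Xi(\theta+\ii\pi)=-\Xi(\theta)$, the substitution $k_\perp\to-k_\perp$ gives the crossing relation
\begin{equation}\label{cross}
w^0=w_f,\qquad w^{\xi+\ii\pi}=\overline{w_{f^\xi}}\quad\text{with }f^\xi\in\cT .
\end{equation}
The symbols of the $f^\xi$ form a bounded subset of $C_{\rm c}^\infty(\Omega)$.

\begin{lemma}\label{wave}
Let $w=w^\zeta$ or $w=\partial_\zeta w^\zeta$ with $\zeta\in\mathcal R$, or let $w=w_f$ with $f\in\cT$ and $\alpha=0$. If $v$ is regular, then for all $N$, uniformly in $n$ and $\zeta$,
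\begin{equation}\label{past}
\|r^N|w(t)|\,v_n(t)\|+\|r^N|w(t)|\,\Pi v_n(t)\|\le C_N\la t\ra^{-N}\quad\text{for }t\le0 .
\end{equation}
If $v$ is also trapped, then
\begin{equation}\label{future}
\|w(t)\cdot\Pi v(t)\|_*\le C\la t\ra^{-2}\e^{2k_0\alpha t}\quad\text{for }t\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts shows that $\partial_\zeta w^\zeta$ has the same form as $w^\zeta$. With $\vartheta=\theta+\xi$,
\begin{align*}
\Im\Xi(\theta+\zeta)&=|k_\perp|\sin\alpha\,(x_1\cosh\vartheta-t\sinh\vartheta),\\
\Xi'(\theta+\zeta)&=|k_\perp|\cos\alpha\,(x_1\cosh\vartheta-t\sinh\vartheta)+\ii|k_\perp|\sin\alpha\,(x_1\sinh\vartheta-t\cosh\vartheta).
\end{align*}
The first line gives $|w|\le C\exp(2k_0\alpha t_++(x_1)_-)$, where $s_\pm=\max\{\pm s,0\}$. The second gives $|\Xi'|\ge C^{-1}(|t|+|x_1|)$ unless $x_1/t\in[\frac12,2]$. Outside this exceptional set, integration by parts in $\theta$ improves the bound on $w$ by any power of $\la t\ra^{-1}$.

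By \eqref{agmon}, \eqref{wPi}, \eqref{prop} and the Cauchy--Schwarz inequality, the norms of $r^N\e^{2(x_1)_-}v_n(t)$ and $r^N\e^{2(x_1)_-}\Pi v_n(t)$ grow at most polynomially in $t$, uniformly in $n$. This proves both bounds outside the exceptional set. For $t<0$ that set lies in $\{x_1\le-|t|/2\}$, where we gain the factor $\e^{-|t|/2}$. For $t>0$ it lies in $\{x_1\ge t/2\}$, where \eqref{loc} applies.
\end{proof}

Let $\cD_\infty$ be the dense space of vectors that are regular as constant sequences. Put $\cA=2\Re w_f$, so that $W(f_t)^*A(x)W(f_t)=A(x)+\cA(t,x)$, and define
\[
X_t[w]v=\int_{-\infty}^t\e^{-\ii(t-s)H}\,w(s)\cdot\Pi\,v(s)\,\dd s .
\]

\begin{lemma}\label{in}
For $f\in\cT$ the limits $a_-^\#(f)v=\lim_{t\to-\infty}\e^{\ii tH}a^\#(f_t)v(t)$ exist on $\cD_\infty$. They map regular sequences to regular sequences and satisfy the canonical commutation relations. Moreover,
\begin{equation}\label{duh}
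\begin{split}
a^*(f_t)v(t)&=\e^{-\ii tH}a_-^*(f)v-\ii X_t[w_f]v,\\
a(f_t)v(t)&=\e^{-\ii tH}a_-(f)v+\ii X_t[\overline{w_f}]v .
\end{split}
\end{equation}
The limit $W_-(f)$ exists, uniformly on each regular sequence, and on $\cD_\infty$ we have $\frac{\dd}{\dd s}W_-(sf)=W_-(sf)(a_-^*(f)-a_-(f))$.
\end{lemma}

\begin{proof}
We have $[H,a^*(f_t)]=a^*(|k|f_t)-w_f(t)\cdot\Pi$, the adjoint relation, and
\begin{equation}\label{weyl}
\frac{\dd}{\dd t}\e^{\ii tH}W(f_t)v(t)=\ii\e^{\ii tH}W(f_t)\bigl(\tfrac12\cA^2-\cA\cdot\Pi\bigr)v(t).
\end{equation}
So \eqref{past} gives the limits and \eqref{duh}.

Let $v\in\cD_\infty\cap\Ran1(|H|\le\lambda)$. The proof of \eqref{past} shows that $\|a_-^\#(f)v\|\le C\|c\|_{C^N}\|r^Nv\|$ for a fixed $N$, with $C$ depending only on $\lambda$ and $\operatorname{supp}c$. Differentiate the identity $\e^{-\ii tH}a_-^\#(f)v=a_-^\#(f_t)v(t)$ at $t=0$. Since $\||k|^jc\|_{C^N}\le C^{j+1}$, and $\|r^NH^jv\|\le C^j\|r^Nv\|$ by \eqref{prop}, we get
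\[
\|H^ja_-^\#(f)v\|\le C^{j+1}\|r^Nv\|\quad\text{for all }j .
\]
Thus $a_-^\#(f)v=h(H)a_-^\#(f)v$ for an $h$ depending only on $f$ and $\lambda$. Apply $r^Nh(H)$, now with any $N$, to \eqref{duh} at $t=0$. Then \eqref{ell}, \eqref{prop} and \eqref{past} prove regularity. The commutation relations pass to the limit as form identities, and the last assertion does so in integrated form.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2}]
Call a regular sequence $v$ \emph{null} if $\|v\|_*=0$. The operators $a_-^\#(f)$ preserve null sequences, because $\|Yv_n\|^2=\la v_n,Y^*Yv_n\ra$ for $Y=a_-^\#(f)$.

\smallskip\noindent\emph{Step 1.} We show that $a_-(f')u$ is null for all $f'\in\cT$. Plancherel's theorem in $|k|$ and the Cauchy--Schwarz inequality in the angles give
\[
\int_\R\|a(f'_t)u_n\|^2\,\dd t\le C\la\Hf\ra_{u_n}\le C .
\]
Also $\|a(f'_t)(u(t)-\e^{-\ii t\lambda_0}u)\|_*=0$, since $\|a(f'_t)v\|^2\le C\|v\|\|\Hf v\|$. Averaging \eqref{duh} over $-2s\le t\le-s$ yields $\|a_-(f')u\|_*\le Cs^{-1/2}$ for all $s\ge1$, as required.

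Fix $f\in\cT_0$ and put $u^{(m)}=a_-^*(f)^mu$ and $u^{(-1)}=0$. By the commutation relations,
\begin{equation}\label{lower}
a_-(f')u^{(m)}=m\la f',f\ra u^{(m-1)}\quad\text{modulo null sequences.}
\end{equation}

\smallskip\noindent\emph{Step 2.} We prove by induction that every $u^{(m)}$ is trapped. Assume this for $u^{(m-1)}$ and $v=u^{(m)}$. For $f'\in\cT$ the operator $a^\#(f'_t)$ changes $Q$ by at most $1$, and $\Hf$ commutes with $Q$. Hence Lemma~\ref{Qdec} and \eqref{loc} give
\begin{equation}\label{tail}
\begin{split}
&\|1(|Q|>F|t|/4)a^\#(f'_t)v(t)\|_*\\
&\qquad\le C\|1(|Q|>F|t|/4-1)v(t)\|_*^{1/2}\|(\Hf+1)v(t)\|_*^{1/2}\le C\e^{-\gamma|t|}.
\end{split}
\end{equation}
Together with \eqref{duh} and \eqref{past}, this proves the trapping condition for $u^{(m+1)}$ as $t\to-\infty$. For $t\to+\infty$ it remains to show that $\|Y_t(0)\|_*\to0$, where
\[
Y_t(\zeta)=1(Q>Ft/4)X_t[w^\zeta]v .
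\]
For fixed $t\ge0$, the terms $Y_{t,n}$ of this sequence are holomorphic inside $\mathcal R$, continuous on $\mathcal R$, and bounded uniformly in $n$. By Lemma~\ref{wave},
\begin{equation}\label{Yb}
\|Y_t(\zeta)\|_*+\|\partial_\zeta Y_t(\zeta)\|_*\le C\e^{2k_0\alpha t}\quad\text{on }\mathcal R .
\end{equation}
On the top side, \eqref{cross} and \eqref{duh} give
\[
\ii X_t[w^{\xi+\ii\pi}]v=a(f^\xi_t)v(t)-\e^{-\ii tH}a_-(f^\xi)v .
\]
By \eqref{tail}, \eqref{lower} and Lemma~\ref{Qdec}, we therefore have $\|Y_t(\xi+\ii\pi)\|_*\le C\e^{-\gamma t}$. Consider the subharmonic functions
\[
\log\|Y_{t,n}(\zeta)\|-2k_0\alpha t+\gamma t\,\frac{\cos(\pi\xi)\sinh(\pi\alpha)}{\sinh\pi^2}.
\]
On $\partial\mathcal R$ their upper limit in $n$ is bounded by a constant independent of $t$. The Poisson integral and Fatou's lemma give the same bound inside. By the choice of $k_0$, this implies $\|Y_t(\ii\alpha)\|_*\le C\e^{-2k_0\alpha t}$. Using \eqref{Yb} again,
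\[
\|Y_t(0)\|_*\le C\e^{-2k_0\alpha t}+C\alpha\,\e^{2k_0\alpha t}.
\]
Take $\alpha=s/t$, let $t\to\infty$, and then let $s\to\infty$. This completes the induction.

\smallskip\noindent\emph{Step 3.} Let $D=a_-^*(f)-a_-(f)$. By \eqref{lower}, $D^mu$ is a linear combination of $u^{(0)},\dots,u^{(m)}$ modulo null sequences. Thus it is regular and trapped, and it obeys \eqref{loc}. As for a Fock vacuum, $\|D^mu\|_*^2=(2m-1)!!\,\|f\|^{2m}$. By Lemma~\ref{in} and Taylor's formula,
\[
\Bigl\|W_-(f)u-\sum_{j<m}D^ju/j!\Bigr\|_*\le\|D^mu\|_*/m!\to0\quad\text{as }m\to\infty .
\]
Since $\e^{-\ii tH}$ is unitary, the proposition follows.
\end{proof}

\subsection{An ionizing pulse}

The pulse will be a steep front that moves with the speed of light and pushes the electron ahead of it. Call $f\in\cT_0$ \emph{admissible} if
\begin{equation}\label{adm}
\la f,(|k|-k_1)f\ra\le1,\qquad |\cA(t,x)|\le t^{-2}\ \text{ for }t\le-1,\ |x|\le|t|/2 .
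\end{equation}

\begin{lemma}\label{pulse}
For any $M,S\ge2$ there is an admissible $f$ such that
\begin{equation}\label{wall}
|\cA_2(t,x)-M|\le1\quad\text{for }|t|,|x|\le S,\ x_1\le t-1 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the Banach space of continuous functions $\varphi$ on $(-\infty,2S]$ with $\la s\ra^2\varphi(s)\to0$ at $-\infty$, normed by $\sup\la s\ra^2|\varphi|$. The functions $\int\e^{-\ii\omega s}\varphi_0(\omega)\,\dd\omega$ with $\varphi_0\in C_{\rm c}^\infty((0,k_0))$ are dense in it. Indeed, an annihilating functional is a tempered measure on a half-line. Its Fourier transform is the boundary value of a function holomorphic in a half-plane, and it vanishes on an interval, so it is zero. We can therefore choose $\varphi(s)=2\Re\int\e^{-\ii\omega s}\varphi_0(\omega)\,\dd\omega$ with
\[
|\varphi(s)|\le\tfrac14\la s\ra^{-2}\ \text{ for }s\le0,\qquad |\varphi(s)-M|\le\tfrac12\ \text{ for }\tfrac12\le s\le2S .
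\]
Let $\rho$ be a smooth probability density with compact support in the sector
\[
\Sigma=\{\vartheta\in\mathbb S^2\mid 0<|\vartheta-e_1|<1/(4S),\ \varepsilon_2(\vartheta)>1-1/(2M)\}.
\]
The symbol $c(\omega\vartheta)=\omega^{-2}\varphi_0(\omega)\rho(\vartheta)$ defines $f\in\cT_0$ with
\[
\cA(t,x)=\int\varphi(t-\vartheta\cdot x)\varepsilon(\vartheta)\rho(\vartheta)\,\dd\vartheta .
\]
This gives \eqref{wall} and the second part of \eqref{adm}. Finally,
\[
\la f,(|k|-k_1)f\ra=C_{\varphi_0}\int(1-\vartheta_1)\rho^2\,\dd\vartheta .
\]
Take $\rho=\phi/(I_\phi(1-\vartheta_1))$, where $\phi\in C_{\rm c}^\infty(\Sigma;[0,1])$ and $I_\phi=\int\phi(1-\vartheta_1)^{-1}\dd\vartheta$. The last display is then at most $C_{\varphi_0}/I_\phi$. This can be made less than $1$, because $\int_\Sigma(1-\vartheta_1)^{-1}\dd\vartheta=\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3}]
All constants in this proof are independent of $n$ and of the admissible function $f$.

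\smallskip\noindent\emph{Step 1.} We reduce to a finite initial time. For $t\le-1$ let $\phi_t=\chi(4|x|/|t|)$. By \eqref{weyl}, the derivative of $\e^{\ii tH}W(f_t)\phi_tu(t)$ equals
\[
\e^{\ii tH}W(f_t)\Bigl(\ii\bigl(\tfrac12\cA^2-\cA\cdot\Pi\bigr)\phi_t+\ii[H,\phi_t]+\partial_t\phi_t\Bigr)u(t).
\]
By \eqref{loc} and \eqref{adm}, its seminorm $\|\cdot\|_*$ is at most $Ct^{-2}$. Also $\|(1-\phi_t)u(t)\|_*\to0$ as $t\to-\infty$. By the uniform convergence in Lemma~\ref{in}, we can fix $t_0\le-1$, independent of $f$, with
\[
\|W_-(f)u-\e^{\ii t_0H}W(f_{t_0})\phi_{t_0}u(t_0)\|_*\le\tfrac18 .
\]
The vectors $v=\phi_{t_0}u_n(t_0)$ are bounded in $\cD_1$ and have norm at most $1$. Put
\[
\psi(t)=\e^{-\ii(t-t_0)H}W(f_{t_0})v\in\cD_1 .
\]
It suffices to find $f$ such that $\|1(x_1\le t/2)\psi(t)\|\le\frac38$ for large $t$, uniformly in $n$.

\smallskip\noindent\emph{Step 2.} We claim that for each $t_2$ there is $C(t_2)$ such that, for $t_0\le t\le t_2$ and $|s|\le2$,
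\begin{gather}
\|\Pi\psi\|+\|T^{1/2}\psi\|+\|r\psi\|+\|(A-\cA)\psi\|\le C(t_2),\label{ap1}\\
\|(\e^{\ii sp_2}-1)\psi\|^2\le C(t_2)|s| .\label{ap2}
\end{gather}
By \eqref{hardy}, for large $C$ the quantity
\[
N(t)=\la K_1+V+r^2+C\ra_\psi=\la H-P+Fx_1+r^2+C\ra_\psi
\]
is comparable with $\la\Pi^2+T+r^2\ra_\psi$. The two conditions \eqref{adm} bound $\la T\ra_\psi$ and $\|\Pi\psi\|=\|(\Pi-\cA)v\|$ at $t=t_0$. So $N(t_0)\le C$. Since $|\partial_1V|\le C\varrho^2$,
\[
N'(t)=\la-F+\partial_1V+F\Pi_1\ra_\psi+2\Re\la x\psi,\Pi\psi\ra\le CN(t).
\]
Gronwall's inequality bounds the first three terms of \eqref{ap1}.

The vector $\psi^0=W(f_t)^*\psi$ solves the Schr\"odinger equation with $\Pi$ replaced by $\Pi-\cA$, and $\psi^0(t_0)=v$. Thus
\[
\frac{\dd}{\dd t}\la\Hf\ra_{\psi^0}=\Re\bigl\la(\Pi-\cA)\psi^0,\ii[\Hf,A]\psi^0\bigr\ra\le C\|\Pi\psi\|\,\la\Hf+1\ra_{\psi^0}^{1/2}.
\]
This bounds $\la\Hf\ra_{\psi^0}$, and hence $\|A\psi^0\|=\|(A-\cA)\psi\|$.

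For \eqref{ap2} let $\delta A$ and $\delta V$ be the increments of $A$ and $V$ under $x\to x+se_2$. Then
\[
-\ii\frac{\dd}{\dd t}\la\e^{\ii sp_2}\ra_\psi=\tfrac12\la\Pi\psi,\delta A\,\e^{\ii sp_2}\psi\ra+\tfrac12\la\delta A\,\psi,\e^{\ii sp_2}\Pi\psi\ra-\la\psi,\delta V\e^{\ii sp_2}\psi\ra .
\]
We have $|\delta V|\le C|s|\varrho(x)\varrho(x+se_2)$. By \eqref{Tb} and \eqref{hardy}, the right-hand side is $O(|s|N(t))$. As $\|p_2\psi(t_0)\|=\|p_2v\|\le C$, the bound \eqref{ap2} follows.

\smallskip\noindent\emph{Step 3.} We show that the electron stays ahead of the front. Assume \eqref{wall} with $S\ge t_2$, and let $0\le t\le t_2$. Put $\phi=\chi(2|x|/S)\chi(x_1-t+3)$. Since
\[
p_2-M=\Pi_2+(A_2-\cA_2)+(\cA_2-M),
\]
\eqref{ap1} gives $\|(p_2-M)\phi\psi\|\le C(t_2)$. With $s=\pi/M$ this implies $\|(\e^{\ii sp_2}+1)\phi\psi\|\le C(t_2)/M$. On the other hand, \eqref{ap2} gives $\|(\e^{\ii sp_2}-1)\phi\psi\|\le C(t_2)M^{-1/2}$. Combining these with the bound on $\|r\psi\|$, we obtain
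\begin{equation}\label{ahead}
\|1(x_1\le t-2)\psi(t)\|\le C(t_2)(M^{-1/2}+S^{-1})\quad\text{for }0\le t\le t_2 .
\end{equation}

\smallskip\noindent\emph{Step 4.} It remains to show that the electron does not return. Pass to the moving frame by $\hat\psi(t)=\e^{\ii tP-\ii Ft^2/2}\psi(t)$. Then
\[
\ii\partial_t\hat\psi=\bigl(K_1-Fx_1+V(x+te_1)\bigr)\hat\psi .
\]
For $t\ge t_1:=8(1+\sum_j|y_j|)$ split
\[
V(x+te_1)=U_t+\tilde U_t;\quad U_t=\chi(-1-4x_1/t)V(x+te_1).
\]
Then $|U_t|\le C$ and $|\partial_tU_t|\le Ct^{-1-\mu}$, while $\tilde U_t$ is supported in $\{x_1\le-t/2\}$. Let $L_t=K_1-Fx_1+U_t$ be as in Lemma~\ref{sa}. Its domain contains $\cD_1$. For $E\ge1$ put $\Theta_t=\chi(|L_t|/E)$. Duhamel's formula, \eqref{agmon} and Hardy's inequality give
\begin{equation}\label{theta}
\|\partial_t\Theta_t\|\le CE^{-1}t^{-1-\mu},\qquad
\|\tilde U_t\Theta_t\|+\|1(x_1\le-t/2)\Theta_t\|\le C_E\e^{-t/2}.
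\end{equation}
Since $L_t$ commutes with $\Theta_t$, it follows that for all $t\ge t_1$
\begin{equation}\label{final}
\begin{split}
\la1-\Theta_t\ra_{\hat\psi(t)}&\le\la1-\Theta_{t_1}\ra_{\hat\psi(t_1)}+CE^{-1}\\
&\quad+C_E\int_{t_1}^\infty\e^{-s/2}\|1(x_1\le s/2)\psi(s)\|\,\dd s .
\end{split}
\end{equation}
To bound the first term, take $C$ with $K_1+C\ge0$ and set
\[
\psi_R=\chi_R\bigl(1+(K_1+C)/R\bigr)^{-1}\hat\psi(t_1).
\]
By \eqref{ap1} at time $t_1$, we have $\|\psi_R-\hat\psi(t_1)\|\le CR^{-1/2}$ and $\|L_{t_1}\psi_R\|\le CR$. So that term is at most $CR^{-1/2}+CR/E$ for every $R\ge1$.

We now choose the parameters in order. First take $E$ so large that the first two terms on the right of \eqref{final} add up to at most $\frac1{32}$. Next take $t_2$ so large that $s\ge t_2$ contributes at most $\frac1{64}$ to the last term. Finally take $M$ and $S$ so large that, by \eqref{ahead}, $t_1\le s\le t_2$ contributes at most $\frac1{64}$. Let $f$ be given by Lemma~\ref{pulse}. Then $\|(1-\Theta_t)\hat\psi(t)\|\le\frac14$ for all $t\ge t_1$. By \eqref{theta},
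\[
\|1(x_1\le t/2)\psi(t)\|=\|1(x_1\le-t/2)\hat\psi(t)\|\le\tfrac14+C_E\e^{-t/2},
\]
which is at most $\frac38$ for large $t$.
\end{proof}

\section{LAP and radiation condition bounds}\label{s5}

We treat the upper signs, the lower ones being analogous. Let $\cH_{\rm c}$ be the space of vectors with compact spectral support for $Q$. It is dense in $\cB$ and in $\cH$.

\subsection{Key bound}

Theorem~\ref{main} lets us absorb the error terms of Lemmas~\ref{ana} and \ref{comm}.

\begin{lemma}\label{key}
Let $I$ be a compact interval and $C_0>0$. For all small $b>0$ there is $C$ with the following property. If $v\in\cD(H)$, $z\in\overline{I_+}$ and $d\ge0$ satisfy $\|(H-z)v\|\le d+C_0b\|(H+\ii)v\|$, then
\[
C_0\|r^{-1}v\|\,\|(H+\ii)v\|\le\tfrac12F\|v\|^2+Cd^2 .
\]
\end{lemma}

\begin{proof}
If $C_0b\le\frac12$, then $\|(H+\ii)v\|\le C_1(\|v\|+d)$ with $C_1$ depending only on $I$. Since $\|(H-\Re z)v\|\le\|(H-z)v\|$, Theorem~\ref{main} gives $\|r^{-1}v\|\le(\epsilon+C_\epsilon b)\|v\|+C_\epsilon d$. Choose first $\epsilon$ and then $b$ small.
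\end{proof}

\subsection{Proof of the resolvent bounds}

\begin{proof}[Proof of Theorem~\ref{lap}]
Let $u=R(z)\psi$. By \eqref{ca}, Lemma~\ref{key} applies to $v=\sigma_\ell u$ with $d=\|\psi\|$. Fix a small $b$. Since $\Im z>0$ and $\tau_\ell\le1$, \eqref{cb} gives
\begin{align*}
\tfrac12Fb\|\sigma_\ell u\|^2-C\|\psi\|^2&\le-2\Im\la Hu,(\tau_\ell-1)u\ra\\
&\le-2\Im\la\psi,(\tau_\ell-1)u\ra\le4\|\psi\|_{\cB}\|u\|_{\cB^*}.
\end{align*}
Taking the supremum over $\ell$ yields $\|u\|_{\cB^*}^2\le C\|\psi\|_{\cB}(\|\psi\|_{\cB}+\|u\|_{\cB^*})$. As $\|u\|_{\cB^*}\le\|u\|<\infty$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rad}]
Let $v\in\cD(H)$, $z\in\overline{I_+}$ and $\psi=(H(\ii b)-z)v$. For small $b$, Lemmas~\ref{ana} and \ref{key} give
\[
-\Im\la v,\psi\ra\ge\tfrac12Fb\|v\|^2-C\|\psi\|^2 .
\]
Hence $\|v\|\le C\|\psi\|$, uniformly in $z$. If $\Im z\ge\frac12$, $|s|\le2b$ and $b$ is small, then $H(s)-z$ is invertible by a Neumann series. By connectedness and the uniform bound, $H(\ii b)-z$ is invertible on $\overline{I_+}$, and so on a neighbourhood of it. For $\eta,\eta'\in\cH_{\rm c}$ and small real $s$,
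\[
\la\eta',R(z)\eta\ra=\la\e^{\ii\bar sQ}\eta',(H(s)-z)^{-1}\e^{\ii sQ}\eta\ra .
\]
Continue this to $s=\ii b$ for $\Im z\ge\frac12$, and then in $z$. We find $\e^{-bQ}R(z)\e^{bQ}=(H(\ii b)-z)^{-1}$ on $\cH_{\rm c}$ for $z\in I_+$. Both assertions follow by closure.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{ac}]
By Theorem~\ref{rad} and Stone's formula, the spectral measure of any non-zero $\eta\in\cH_{\rm c}$ is absolutely continuous, with a density that is real analytic on $\R$. This density cannot vanish on an interval, and $\cH_{\rm c}$ is dense.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{som}]
For $\psi\in\cH_{\rm c}$, Theorem~\ref{rad} shows that each $1_nR(z)\psi$ converges as $z\to\lambda+\ii0$, and that $\|1_nR(\lambda+\ii0)\psi\|\le C\e^{bn}$. By Theorem~\ref{lap} and density, the limit exists for all $\psi\in\cB$ and has both stated properties.

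For uniqueness, let $\phi\in\cB^*$ solve $(H-\lambda)\phi=0$, with $\|1_n\phi\|\to0$ as $n\to-\infty$. Take $\eta\in\cH_{\rm c}$, $z=\lambda-\ii\epsilon$ with $0<\epsilon\le1$, and $w=R(z)\eta$. There is $\delta>0$ such that $R(z)(H(s)-H)$ has norm at most $\frac12$ on $\cD(H)$ for $|s|\le\delta\epsilon$. By analytic continuation $\e^{\ii sQ}w=(H(s)-z)^{-1}\e^{\ii sQ}\eta$ for these $s$. Theorem~\ref{lap} implies $\|R(z)\|_{\cB\to\cD(H)}\le C\epsilon^{-1/2}$, and so $\|\e^{\pm\delta\epsilon Q}w\|\le C\epsilon^{-1/2}$. Consequently $w,Hw\in\cB$ and $\|w\|_{\cB}\le C/\epsilon$. Moreover $\|\e^{bQ}w\|\le C$ by Theorem~\ref{rad}. Thus for every $m$
\[
|\la\eta,\phi\ra|=\epsilon|\la w,\phi\ra|\le C\sup_{n<-m}\|1_n\phi\|+C_m\epsilon .
\]
Letting $\epsilon\to0$ and then $m\to\infty$ gives $\phi=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ion}]
Let $\frac12<s\le1$. As $\la Q\ra^{-s}$ maps $\cH$ into $\cB$, Theorem~\ref{lap} shows that it is $H$-smooth in Kato's sense on every bounded interval \cite[Theorem~XIII.30]{RS}. The operator $h(H)r^{-1}$ maps $\cH$ into $\cD_1\subset\cD(Q)$, so $r^{-s}h(H)\la Q\ra^s$ is bounded by interpolation. By \eqref{hardy} and \eqref{ims}, used near the nuclei, $\varrho r^{-s}h(H)\la Q\ra^s$ is bounded too. Hence for bounded $I$
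\[
\int_\R\|\varrho r^{-s}\e^{-\ii tH}1(H\in I)u\|^2\,\dd t\le C_I\|u\|^2 .
\]
The integrand is Lipschitz in $t$, so it tends to $0$. Density gives the first assertion.

Include the singular points of both $V$ and $V'$ in $\varrho$. Then $|V-V'|^{1/2}\le C\varrho r^{-s}$ for some $s>\frac12$. Thus $|V-V'|^{1/2}$ is relatively bounded, and smooth on every bounded interval, for both $H$ and $H'$. Under these hypotheses the wave operators exist in both directions and are mutually inverse \cite[Theorem~XIII.31]{RS}.
\end{proof}

\end{document}
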